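\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\def\Z{\mathbb{Z}} \def\R{\mathbb{R}} \def\D{\mathbb{D}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{dfn*}{Definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\newtheorem*{discq*}{Discussion and Questions}

\title{The Knotting of Loop-Erased Random Walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The scaling limit of loop-erased random walk in $\Z^3$ is known to be a simple curve of Hausdorff dimension $\beta>1$. We determine how knotted this curve is. Almost surely none of its subarcs is tame. If its ends are joined by a chord, then the least bridge number of a knot within distance $\varepsilon$ of it is $\varepsilon^{-\beta+o(1)}$, the fastest growth that its regularity allows. On the lattice, we prove the Frisch--Wasserman--Delbr\"uck conjecture for the walk and for the cycles of the uniform spanning tree.

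The knots that pattern theorems find in lattice polymers have bounded size, and leave no trace in a scaling limit. We make repeated attempts to lead the walk through a knotted tube of arbitrary width, and show that the rest of the path is unlikely to spoil all the successful attempts.
\end{abstract}

\section{Introduction}

Frisch and Wasserman~\cite{FW} and Delbr\"uck~\cite{Del} conjectured that a long ring polymer is knotted with high probability. This was proved for self-avoiding lattice polygons by Sumners and Whittington~\cite{SW} and by Pippenger~\cite{Pip}, and for Gaussian polygons by Diao, Pippenger and Sumners~\cite{DPS}. These proofs find tight knots, made of a bounded number of steps, which shrink to points when the polymer is rescaled. What is known about the size of knots in self-avoiding models comes mostly from simulations, e.g.~\cite{MOSZ}.

Do knots survive in the scaling limit of a self-avoiding path, and if so, how many? We answer both questions for Lawler's \emph{loop-erased random walk}~\cite{Law80}, a self-avoiding model whose limit is known to exist in three dimensions.

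Let $\D\subset\R^3$ be the open unit ball, let $N$ be a power of two, and put $D=\Z^3\cap N\D$. Denote by $\partial D$ the lattice points outside $D$ that have a neighbor in $D$. Run a simple random walk from $x\in D$ until it reaches $\partial D$, erasing each loop as soon as it is formed. The result is a self-avoiding path $\eta_x$, which we regard as a polygonal curve. Write $\gamma_N=\eta_0/N$. The following statement collects the work of Lawler, Kozma, Sapozhnikov, Shiraishi and Li.

\begin{thm}[\cite{Law99,Koz,SS,Shi18,Shi19,LS1,LS2}]\label{limit}
There is a constant $\beta\in(1,5/3]$ with the following property. If $\gamma_N$ is traversed at $N^\beta$ steps per unit time, then as $N\to\infty$ it converges in law, uniformly and together with its duration, to a random curve $\gamma:[0,T]\to\overline{\D}$. Almost surely $\gamma$ is injective, meets the unit sphere only at $\gamma(T)$, is H\"older continuous of every order less than $1/\beta$, and has an image of Hausdorff dimension~$\beta$.
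\end{thm}

Numerically $\beta\approx1.624$~\cite{Wil10}. Join the ends of $\gamma$ by a straight chord to obtain a closed curve $\Gamma$, and define $\Gamma_N$ in the same way.

We measure the knotting that is visible at a given resolution. The \emph{Fr\'echet distance} $d$ between two curves is the infimum of their uniform distance over all parametrizations. Let $b(\Gamma,\varepsilon)$ be the least bridge number of a tame knot $K$ with $d(K,\Gamma)<\varepsilon$. Let $s(\Gamma,\varepsilon)$ be the least number of edges of a polygonal knot with this property. At most half of the vertices of a polygon are local maxima in a generic direction, so $2b\le s$.

\begin{example*}
Roughness permits knotting but does not force it.
\begin{enumerate}
\item If a closed curve is H\"older of order $h$, then $s=O(\varepsilon^{-1/h})$. Inscribe a polygon at equal time steps, and move its vertices into general position.
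\item A planar Jordan curve has $b=1$ at every resolution, whatever its dimension.
\end{enumerate}
\end{example*}

Our main result says that loop-erased walk attains the first bound.

\begin{thm}\label{exponent}
Almost surely,
$$ \lim_{\varepsilon\to0}\frac{\log b(\Gamma,\varepsilon)}{\log(1/\varepsilon)}\;=\;\lim_{\varepsilon\to0}\frac{\log s(\Gamma,\varepsilon)}{\log(1/\varepsilon)}\;=\;\beta\;. $$
\end{thm}

An arc is \emph{tame} if a homeomorphism of $\R^3$ carries it onto a straight segment, and \emph{wild} otherwise. Wild arcs are familiar from constructions such as those of Fox and Artin~\cite{FA}. Here one arises as the limit of a lattice model.

\begin{thm}\label{wild}
Almost surely, every nondegenerate subarc of $\gamma$ is wild.
\end{thm}

Theorems~\ref{exponent} and~\ref{wild} are proved in Section~\ref{continuum}. In fact we find every knot type near every point of $\gamma$, at all small scales.

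\medskip
The same estimates apply on the lattice. Identify $\partial D$ to a single root, and choose a spanning tree of the resulting graph uniformly at random. By Wilson's theorem~\cite{Wil96}, the \emph{branch} from $x$ to the root has the law of $\eta_x$. If an edge $xw$ is not in the tree and the branches of $x$ and $w$ meet in $D$, then this edge closes a lattice polygon, called its \emph{fundamental cycle}.

\begin{thm}\label{lattice}
There is a constant $C$ such that the following hold with probability tending to one as $N\to\infty$.
\begin{enumerate}
\item $N^\beta/(\log N)^{11}\;\le\; b(\Gamma_N,1/N)\;\le\; N^\beta\log N$.
\item Every fundamental cycle that is closed by an edge in $\frac N2\D$, and has diameter at least $C(\log N)^3$, is knotted.
\end{enumerate}
\end{thm}

Theorem~\ref{lattice} is proved in Section~\ref{walks}. Since the walk has about $N^\beta$ steps, its bridge number is linear in its length up to logarithmic factors.

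\medskip
The closest earlier results concern walks with independent increments. Kendall~\cite{Ken} showed that Brownian motion passes through infinitely many knotted tubes, and Jungreis~\cite{Jun} showed that long Gaussian polygons are satellite knots with high probability. We borrow from them the idea of detecting a knot by the passage through a tube. The Brownian path is not simple, however, and we know of no earlier proof that the scaling limit of a self-avoiding model is knotted.

Two difficulties are specific to our setting. First, the future of a loop-erased walk is a random walk conditioned to avoid its past, an event of small probability. We deal with this at times when the past lies in a half-space, using an estimate of the kind introduced by Masson~\cite{Mas}. Second, a wide tube can be entered again by a later part of the path, which may undo the knot. We show that successful attempts outnumber such returns, except with stretched exponentially small probability. This bound is strong enough for a union bound over all locations, and that is what yields the sharp exponent.

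\section{Tubes and Bridge Number}\label{tubes}

Fix a tame knot type $J$. Let $\alpha\subset\R^3$ be a smoothly embedded line that agrees with the first coordinate axis outside the ball of radius $1/2$, and is tied in $J$ inside it. Choose $0<\delta<1/100$ so that the closed $4\delta$-neighborhood of $\alpha$ is tubular. Let $X$ be the closed unit ball minus the open $4\delta$-neighborhood of $\alpha$. Then $X$ is a copy of the exterior of $J$. The disc
$$ \Delta=\{\,y: y_1=3/4,\; y_2^2+y_3^2\le(4\delta)^2\,\} $$
cuts across the tube, and $\partial\Delta$ is a meridian on the torus $\partial X$.

A \emph{frame of size $r$} is an orientation-preserving similarity $\varphi$ of $\R^3$ with ratio $r$. Its \emph{ball} is the image of the closed ball of radius $2$ about the origin.

\begin{dfn*}
Let $0<u\le3\delta$. A curve $\sigma$, open or closed, \emph{ties $J$ at $\varphi$ with error $u$} if $\varphi^{-1}(\sigma)$ satisfies three conditions.
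\begin{enumerate}
\item[(a)] Its endpoints, if any, have norm at least $2-u$.
\item[(b)] All its points of norm less than $2-u$ are within distance $u$ of $\alpha$.
\item[(c)] Its algebraic intersection number with $\Delta$ is $\pm1$.
\end{enumerate}
\end{dfn*}

By (a) and (b) the curve avoids $\partial\Delta$ and does not end on $\Delta$, so the number in (c) is defined. The curve may behave arbitrarily inside the tube. Adding or deleting arcs that are disjoint from the ball of $\varphi$ has no effect on the definition.

\begin{lemma}\label{stable}
Suppose that $\sigma$ ties $J$ with error $u$ at a frame of size $r$. If $d(\sigma,\sigma')<tr$ and $u+t\le3\delta$, then $\sigma'$ ties $J$ at the same frame with error $u+t$.
\end{lemma}

\begin{proof}
Parametrize the two curves at uniform distance less than $tr$. By the triangle inequality, every curve of the linear homotopy between them satisfies (a) and (b) with error $u+t$. So the homotopy avoids $\varphi(\partial\Delta)$ and keeps the endpoints off $\varphi(\Delta)$. Hence it preserves the intersection number.
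\end{proof}

The next lemma is a standard count of Fox colorings. We allow wild curves, as needed for Theorem~\ref{wild}.

\begin{lemma}\label{colors}
Let $K$ be a simple closed curve that ties the trefoil, with error $3\delta$, at $m\ge1$ frames with disjoint balls. Then $\pi_1(\R^3\setminus K)$ is not abelian. If $K$ is tame, then its bridge number is at least~$m$.
\end{lemma}

\begin{proof}
Work in $S^3$. The copies $X_1,\dots,X_m$ of $X$ in the $m$ frames are disjoint from each other and from $K$. Let $W$ be the complement of $K$ and of their interiors. It is connected, since a simple closed curve does not separate a connected $3$-manifold. Fix a transposition $\tau$ in the symmetric group $S_3$, and map $\pi_1(W)$ to $S_3$ by $g\mapsto\tau^{\mathrm{lk}(g,K)}$.

On the torus $\partial X_i$, this map sends the meridian to $\tau$, by condition (c). It sends the longitude to the identity, since the longitude bounds a surface in $X_i$. The trefoil group has three homomorphisms to $S_3$ that send a given meridian to $\tau$, and two of them are onto. All three kill the longitude, which lies in the second commutator subgroup.

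By van Kampen's theorem, we may choose one of these three for each $X_i$ independently. This gives $3^m$ distinct homomorphisms from $\pi_1(S^3\setminus K)$ to $S_3$, all but one of them onto. If $K$ is tame, each of them sends every meridian of $K$ to a transposition. The group of a knot with bridge number $b$ is generated by $b$ meridians, so $3^m\le3^b$.
\end{proof}

\begin{rmk*}
For tame $K$, the same colorings show that the first homology of the double branched cover needs at least $m$ generators. Hence the unknotting number is at least $m$ and the genus is at least $m/2$; see~\cite{Lic}. Our lower bounds on the bridge number therefore hold for these invariants too, up to a factor of two.
\end{rmk*}

\section{Loop-Erased Walks are Knotted}\label{walks}

Write $Q(x,a)=\{y\in\R^3:|y-x|_\infty\le a\}$. The constants $c,C>0$ may change from line to line, and depend only on $J$ unless indicated. We use three standard facts about simple random walk in $\Z^3$, for which see~\cite{Law91,LL}.

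\begin{itemize}
\item[(R1)] Let $x\in\Z^3$ and $a\ge1$. A walk started at $y$, where $|y-x|_\infty\ge2a$, visits $Q(x,a)$ with probability at most $\min\left(Ca/|y-x|_\infty,\;1-c\right)$.
\item[(R2)] \emph{Harnack's inequality.} The values of a positive harmonic function on the lattice half-space $\{y_1>0\}$ differ by at most a factor $C$ on the box $[r,10r]\times[-10r,10r]^2$.
\item[(R3)] \emph{The domain Markov property.} Given an initial segment of $\eta_x$, the rest is the loop erasure of a walk started at its tip, conditioned to reach $\partial D$ before returning to the segment, and stopped on $\partial D$.
\end{itemize}

From now on the paths $\eta_x$ are the branches of one uniform spanning tree. Let $\eta_{w|x}$ be the initial part of $\eta_w$, up to and including its first point on $\eta_x\cup\partial D$. By Wilson's algorithm~\cite{Wil96}, given $\eta_x$, this is the loop erasure of an independent walk from $w$ stopped on $\eta_x\cup\partial D$.

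All our theorems follow from one estimate, which is uniform in the size of the knot.

\begin{prop}\label{main}
There is $r_0=r_0(J)$ such that the following holds. Let $r\ge r_0$ and $\rho$ be positive integers, and let $x,w\in D$ with $Q(x,2\rho)\subset N\D$. With probability at least
$$ 1-C\exp\left(-c\,(\rho/r)^{1/3}\right) $$
there is a frame of size $r$, whose ball lies in $Q(x,\rho)\setminus Q(x,\rho/2)$, such that
\begin{enumerate}
\item the part of $\eta_x$ up to its first visit to $\partial Q(x,\rho)$ ties $J$ at this frame with error $\delta$;
\item the ball is disjoint from the rest of $\eta_x$, and from $\eta_{w|x}$.
\end{enumerate}
\end{prop}

We begin with three lemmas on a walk that avoids an obstacle behind it. Let $A\subset\Z^3$ be a finite set that contains $0$, and whose other points have negative first coordinate. For a walk started at $0$ and an integer $a\ge1$, define the following events.
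\begin{itemize}
\item[$E$:] the walk never returns to $A$.
\item[$E_a$:] it does not return to $A$ up to and including its first visit to $\partial Q(0,a)$.
\item[$F_a$:] its first visit to $\partial Q(0,a)$ is on the front face $\{y_1=a\}$.
\end{itemize}
No constant below depends on $A$. The first lemma and its proof are adapted from Masson's planar estimate~\cite{Mas}; see also~\cite{BJ}.

\begin{lemma}\label{front}
$P[E_a\cap F_a]\ge P[E_a]/6$.
\end{lemma}

\begin{proof}
For $y\in Q(0,a)$, let $h(y)$ be the probability that a walk from $y$ first meets $\partial Q(0,a)$ on the front face. Then $h(0)=1/6$. We claim that $h(y)\le1/6$ whenever $y_1\le0$.

Run the walk in continuous time, so that its coordinates are independent. It exits through the front face when the first coordinate reaches $a$ before $-a$, and before either of the others reaches $\pm a$. Raising the starting value $y_1$ to $0$ can only help, as one sees by translating the path. Replacing $y_2$ by $0$ stochastically delays the exit of the second coordinate, since a walk from $0$ must visit $\pm y_2$ before $\pm a$. The same goes for $y_3$, and the claim follows.

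Now stop the martingale $h$ when the walk from $0$ returns to $A$ or reaches $\partial Q(0,a)$. This gives $\frac16\le P[E_a\cap F_a]+\frac16(1-P[E_a])$.
\end{proof}

\begin{lemma}\label{escape}
If $A\subset Q(0,2\rho)$ and $a\le\rho$, then $P[E]\ge c\,(a/\rho)\,P[E_a]$.
\end{lemma}

\begin{proof}
After $E_a\cap F_a$, the first coordinate reaches $4\rho$ before $0$ with probability $a/(4\rho)$. From there the walk avoids $Q(0,2\rho)$ forever with probability at least $c$, by (R1). Apply Lemma~\ref{front}.
\end{proof}

Next we place a knotted tube in front of the walk. Let $\varphi_r(y)=5re_1+ry$. Let $Z_r$ be the set of points with $y_1\ge2r$ that are within distance $\delta r$ of $\varphi_r(\alpha)$, and put
$$ Y_r\;=\;Q(0,2r)\;\cup\; Z_r\;\cup\;\{y:|y|_\infty\ge8r\}\;. $$
Thus $Y_r$ consists of an inner cube and an outer region, connected only by the tube. The ball of $\varphi_r$ meets $Y_r$ only in $Z_r$, and the disc $\varphi_r(\Delta)$ separates the inner cube from the outer region within $Y_r$. Consequently,
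\begin{equation}\label{forced}
\text{every path in $Y_r$ from $0$ to the outer region ties $J$ at $\varphi_r$ with error $\delta$.}
\end{equation}

\begin{lemma}\label{attempt}
There is $r_0$ such that for all integers $r\ge r_0$,
$$ P\left[E,\text{ and the walk stays in }Y_r\text{ forever}\right]\;\ge\; c\,P[E]\;. $$
\end{lemma}

\begin{proof}
Let $H(y)$ be the probability that a walk from $y$ never visits $A$. This function is positive and harmonic on $\{y_1>0\}$. For every integer $t\ge1$,
\begin{equation}\label{mirror}
H(y)\;\le\; H(2t-y_1,\,y_2,\,y_3)\qquad\text{if } y_1\le t\;.
\end{equation}
Indeed, let two walks from these points mirror each other until they meet on the plane $\{y_1=t\}$, and move together afterwards. The second walk cannot visit $A$ before they meet.

Let $M$ be the maximum of $H$ on $Q(0,8r)$. The Markov property gives
\begin{equation}\label{upper}
P[E]\;\le\; P[E_r]\,M\;.
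\end{equation}
By \eqref{mirror} with $t=r$ and by (R2), we have $H(r,z_2,z_3)\ge cM$ whenever $|z_2|,|z_3|\le r$. Let $L\ge17$ be an odd integer and let $z=(Lr,z_2,z_3)$. Another use of \eqref{mirror} gives $H(z)\ge cM$, with $c$ independent of $L$. On the other hand, a walk from $z$ visits $Q(0,8r)$ and still avoids $A$ with probability at most $(C/L)M$, by (R1). We fix $L$ so large that
\begin{equation}\label{away}
P\left[\text{a walk from $z$ never visits } A\cup Q(0,8r)\right]\;\ge\; cM\;.
\end{equation}

We now steer the walk in three phases. First, let $E_r\cap F_r$ occur, which has probability at least $P[E_r]/6$.

Second, consider the route that goes straight from the exit point to $\frac32re_1$, and continues along $\varphi_r(\alpha)$. Its $\delta r$-neighborhood lies in $Y_r\cap\{y_1>0\}$. We require the walk to stay in this neighborhood until its first coordinate equals $Lr$. After scaling by $1/r$, the relevant parts of these routes form a compact family. By Donsker's theorem and the support theorem for Brownian motion, this phase has probability at least $c$ for all $r\ge r_0$, uniformly in the exit point.

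Third, the walk avoids $A\cup Q(0,8r)$ forever, which by \eqref{away} has probability at least $cM$.

The three phases together keep the walk in $Y_r$ and away from $A$. Their probability is at least $c\,P[E_r]M$, and the lemma follows from \eqref{upper}.
\end{proof}

To prove the proposition, we make one attempt whenever $\eta_x$ first reaches a new member of a family of concentric cubes. The cubes are far enough apart that returns to old attempts are rarer than successes.

\begin{proof}[Proof of Proposition~\ref{main}]
Let $\lambda\ge20$ be a multiple of $4$, to be fixed below. Until then, no constant depends on $\lambda$. Let $m$ be the largest integer with $2\lambda m^3\le\rho/r$. We may assume $m\ge1$, by enlarging the final constant $C$. Put
$$ R=\lambda m^2r\;,\qquad a_j=\rho-(m+1-j)R\quad(1\le j\le m+1)\;. $$
Then $a_1\ge\rho/2$, $a_{m+1}=\rho$, and $\rho/R\le16m$.

Let $v_j$ be the first point of $\eta_x$ on $\partial Q(x,a_j)$, and let $A_j$ be the part of $\eta_x$ up to $v_j$. Translate $v_j$ to $0$, and rotate the lattice so that the outward normal at $v_j$ is $e_1$. In these coordinates $A_j$ is an obstacle as in the lemmas above, and it lies in $Q(0,2\rho)$. By (R3), the rest of $\eta_x$ is the loop erasure of a walk conditioned on the event $E_D$ that it reaches $\partial D$ before returning to $A_j$. By (R1), a walk from $\partial D$ avoids $Q(x,\rho)$ with probability at least $c$. Hence
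\begin{equation}\label{compare}
P[E]\;\le\; P[E_D]\;\le\; C\,P[E]\;.
\end{equation}

\medskip\noindent\emph{Successes.} For $j\le m$, let $\psi_j$ be the frame $\varphi_r$ in the coordinates at $v_j$, and let $B_j$ be its ball. Its center $y_j$ satisfies $|y_j-x|_\infty=a_j+5r$. So $B_j$ is disjoint from $A_j$ and lies in $Q(x,\rho)\setminus Q(x,\rho/2)$. Call attempt $j$ \emph{successful} if $A_{j+1}$ ties $J$ at $\psi_j$ with error $\delta$.

If the conditioned walk from $v_j$ stays in $Y_r$, then so does its loop erasure. The point $v_{j+1}$ lies in the outer region, since $R>8r$. By \eqref{forced} the attempt is then successful. Lemma~\ref{attempt} and \eqref{compare} show that, given $A_j$, success has probability at least a constant $p>0$. The number $S$ of successes therefore dominates a binomial variable, and
\begin{equation}\label{successes}
P[S<pm/2]\;\le\; e^{-pm/8}\;.
\end{equation}

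\medskip\noindent\emph{Returns.} For $2\le i\le m+1$, let $V_i$ be the number of balls among $B_1,\dots,B_{i-1}$ that are met by the part of $\eta_x$ from $v_i$ to $v_{i+1}$. Here $v_{m+2}$ denotes the last point of $\eta_x$. Each ball counted by $V_i$ is also met by the conditioned walk from $v_i$.

A lattice path that meets $B_j$ has a vertex in $Q(y_j,3r)$. For $j<i$, the center $y_j$ is at $\ell^\infty$-distance at least $R/2$ from $Q(v_i,R/4)$, and from every other cube $Q(y_{j'},3r)$. So by (R1), an unconditioned walk from $v_i$ satisfies $E_D$ and visits $q$ given cubes in a given order with probability at most
$$ P[E_{R/4}]\left(\frac{Cr}{R}\right)^q\;=\;P[E_{R/4}]\left(\frac{C}{\lambda m^2}\right)^q. $$
By Lemma~\ref{escape} and \eqref{compare}, we have $P[E_D]\ge c\,P[E_{R/4}]/m$. Summing over at most $m^q$ ordered choices of cubes gives, for $q\ge1$,
$$ \mathbb{E}\left[\tbinom{V_i}{q}\,\middle|\,A_i\right]\;\le\; Cm\left(\frac{C}{\lambda m}\right)^q. $$
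We sum over $q$ and find that $\mathbb{E}[2^{V_i}\mid A_i]\le1+C/\lambda$ for large $\lambda$. Since $V_i$ is determined by $\eta_x$ up to $v_{i+1}$, the total $V=\sum_iV_i$ satisfies $\mathbb{E}[2^V]\le e^{Cm/\lambda}$. For large $\lambda$, Markov's inequality yields
\begin{equation}\label{returns}
P[V\ge pm/8]\;\le\;2^{-pm/16}\;.
\end{equation}

\medskip\noindent\emph{The second branch.} Let $V_0$ be the number of balls met by $\eta_{w|x}$. Given $\eta_x$, this path is contained in an independent walk. Once that walk has visited one cube $Q(y_j,3r)$, the same bound applies to each further cube. Thus, for large $\lambda$,
\begin{equation}\label{other}
P[V_0\ge q]\;\le\; m^q\left(\frac{C}{\lambda m^2}\right)^{q-1}\le\; m\,2^{1-q}\;.
\end{equation}

Fix $\lambda$ so that these bounds hold, and take $q=\lceil pm/8\rceil$. By \eqref{successes}, \eqref{returns} and \eqref{other}, we have $S>V+V_0$ except with probability $Ce^{-cm}$. In that case some successful attempt $j$ has a ball that meets neither $\eta_{w|x}$ nor the part of $\eta_x$ after $v_{j+1}$. The frame $\psi_j$ is as required, and $m\ge c(\rho/r)^{1/3}$.
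\end{proof}

\begin{proof}[Proof of Theorem~\ref{lattice}]
Let $J$ be the trefoil, fix an integer $r\ge\max(r_0,1/\delta)$, and put $\rho=\lceil C_1(\log N)^3\rceil$. Apply Proposition~\ref{main} to all pairs $(x,w)$ with $x\in\frac N2\D$, where $w$ is either $0$ or a neighbor of $x$. There are $O(N^3)$ such pairs. If $C_1$ is large, then with probability tending to one the conclusion holds for all of them. Assume that it does.

If $x$ lies on $\eta_0$, then $\eta_0$ consists of $\eta_{0|x}$ followed by $\eta_x$. Hence $\eta_0$ ties a trefoil inside $Q(x,\rho)$ for each of its vertices $x\in\frac N2\D$. The limit curve takes a positive time to leave $\frac14\D$. So by Theorem~\ref{limit}, with probability tending to one there are at least $N^\beta/\log N$ such vertices. Among them we can choose $cN^\beta/(\rho^3\log N)$ whose cubes are disjoint. The closing chord meets $O(N)$ of these cubes, and $\beta>1$. In the remaining cubes, any knot within one lattice unit of the closed curve ties trefoils with error $2\delta$, by Lemma~\ref{stable}. Lemma~\ref{colors} gives the lower bound in the first assertion.

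For the upper bound, Theorem~\ref{limit} shows that with probability tending to one the polygon $\Gamma_N$ has at most $N^\beta\log N$ edges. A small perturbation makes it a knot.

Finally, the fundamental cycle of $xw$ consists of this edge and the paths $\eta_{x|w}$ and $\eta_{w|x}$. If its diameter exceeds $4(\rho+1)$, then, after possibly exchanging $x$ and $w$, the path $\eta_{x|w}$ leaves $Q(x,\rho)$. The cycle then contains the part of $\eta_x$ that ties the trefoil, and the rest of the cycle avoids the ball. It is knotted by Lemma~\ref{colors}.
\end{proof}

\begin{discq*} ~
\begin{enumerate}
\item We do not expect the power $1/3$ in Proposition~\ref{main} to be optimal. Can it be replaced by $1$? This would reduce $(\log N)^3$ to $\log N$ in Theorem~\ref{lattice}.
\item The topological part of the argument applies to any random curve. To treat the uniform self-avoiding walk in $\Z^3$ one would need, among other things, an analogue of Lemma~\ref{attempt}. We do not know how to prove one, and the question of macroscopic knots in that model remains open.
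\end{enumerate}
\end{discq*}

\section{The Scaling Limit is Wild}\label{continuum}

A union bound over all lattice points is too costly when the scale of the knots is fixed and $N\to\infty$. We use instead the branches from a fixed finite net, which merge quickly with $\eta_0$ when they start close to it. This follows from a Beurling-type estimate of Sapozhnikov and Shiraishi.

\begin{thm}[{\cite[Theorem 3.1]{SS}}]\label{beurling}
There are $\xi>0$ and $C<\infty$ such that for all $N$ and $0<\kappa<1$, the following holds with probability at least $1-C\kappa$. For every $x\in D$ within distance $\kappa^2N$ of $\eta_0$, an independent walk from $x$ hits $\eta_0$ before leaving the ball of radius $\sqrt{\kappa}\,N$ about $x$, with conditional probability at least $1-\kappa^\xi$.
\end{thm}

\begin{lemma}\label{everywhere}
Fix a tame knot type $J$ and $\theta>0$. Almost surely the following holds for all sufficiently small $\rho=2^{-k}$. For every point $z$ of $\gamma$ with $|z|\le1-10\rho$, the curve $\gamma$ ties $J$ with error $2\delta$ at a frame of size at least $\rho^{1+\theta}$, whose ball lies within distance $3\rho$ of $z$.
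\end{lemma}

\begin{proof}
Fix an integer $M\ge\max(4,4/\xi)$. Given a small $\rho=2^{-k}$, put $\kappa=\rho^M$, and let $N$ be large in terms of $\rho$. Choose a deterministic set $\Lambda\subset D$ of $O(\kappa^{-6})$ points such that every point of $D$ is within distance $\kappa^2N$ of $\Lambda$.

Apply Proposition~\ref{main}, with $w=0$, radius $\rho N$ and size $r=\lceil\rho^{1+\theta}N\rceil$, to every $x\in\Lambda$ with $|x|\le(1-7\rho)N$. It fails for some $x$ with probability at most $C\kappa^{-6}\exp(-c\rho^{-\theta/3})$.

Next, reveal $\eta_0$. Choose a maximal $\rho N$-separated set among its vertices of norm at most $(1-8\rho)N$. It has $O(\rho^{-3})$ members. For each of them, select a point $x\in\Lambda$ within distance $\kappa^2N$. By Theorem~\ref{beurling} and Wilson's algorithm, except with probability $C\kappa+C\rho^{-3}\kappa^\xi\le C\rho$, every selected $x$ has a path $\eta_{x|0}$ that ends on $\eta_0$ and is contained in $Q(x,\rho N/2)$.

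Suppose that neither failure occurs, and let $x$ be a selected point. The branches $\eta_x$ and $\eta_0$ coincide except for their initial parts $\eta_{x|0}$ and $\eta_{0|x}$. Both parts avoid the ball given by Proposition~\ref{main}, the first because it lies in $Q(x,\rho N/2)$. Hence $\eta_0$ ties $J$ at the same frame.

We have shown that $\gamma_N$ has the following property $G_{k,N}$, except with probability
$$ \pi_k\;=\;C\rho+C\rho^{-6M}\exp\left(-c\rho^{-\theta/3}\right). $$
For each vertex $z'$ of $\gamma_N$ with $|z'|\le1-8\rho$, the curve $\gamma_N$ ties $J$ with error $\delta$ at a frame of size at least $\rho^{1+\theta}$, whose ball lies within distance $2.8\rho$ of $z'$. Here we used $\rho+\kappa^2+\sqrt3\,\rho<2.8\rho$.

By Theorem~\ref{limit} and Skorokhod's representation, we may assume that $d(\gamma_N,\gamma)\to0$ almost surely. By Fatou's lemma, with probability at least $1-\pi_k$ the property $G_{k,N}$ holds for infinitely many $N$. On this event, take one such $N$ for which $d(\gamma_N,\gamma)+1/N<\delta\rho^{1+\theta}$. Lemma~\ref{stable} then gives the assertion for this value of $\rho$. Since $\sum_k\pi_k<\infty$, the Borel--Cantelli lemma completes the proof.
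\end{proof}

\begin{proof}[Proof of Theorem~\ref{exponent}]
The closed curve $\Gamma$ is H\"older of every order $h<1/\beta$. By the first example in the introduction,
$$ b(\Gamma,\varepsilon)\;\le\; s(\Gamma,\varepsilon)\;\le\;\varepsilon^{-\beta-o(1)}\;. $$

For the lower bound, fix $0<\theta<\beta-1$ and let $J$ be the trefoil. The image of $\gamma$ has Hausdorff dimension $\beta$, and all of it but one point lies in $\D$. So it contains a compact set $F\subset\D$ of Hausdorff dimension greater than $\beta-\theta$. The lower box dimension of $F$ is at least as large. Hence, for every sufficiently small $\rho=2^{-k}$, there are at least $\rho^{-(\beta-\theta)}$ points of $F$ at mutual distances greater than $6\rho$.

Lemma~\ref{everywhere} provides a frame near each of these points, and the balls of these frames are disjoint. The closing chord meets $O(1/\rho)$ of them. Since $\beta-\theta>1$, the curve $\Gamma$ ties trefoils with error $2\delta$ at no fewer than $\frac12\rho^{-(\beta-\theta)}$ frames with disjoint balls, each of size at least $\rho^{1+\theta}$. By Lemmas~\ref{stable} and~\ref{colors},
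$$ b(\Gamma,\varepsilon)\;\ge\;\tfrac12\,\rho^{-(\beta-\theta)}\qquad\text{whenever }\;\varepsilon\le\delta\rho^{1+\theta}\;. $$
Given a small $\varepsilon$, take the smallest $\rho=2^{-k}$ that satisfies this condition. It follows that almost surely
$$ \liminf_{\varepsilon\to0}\frac{\log b(\Gamma,\varepsilon)}{\log(1/\varepsilon)}\;\ge\;\frac{\beta-\theta}{1+\theta}\;. $$
Now let $\theta\to0$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wild}]
Assume that $\gamma$ is injective, meets the unit sphere only at its end, and satisfies Lemma~\ref{everywhere} for the trefoil and $\theta=1$. Suppose that a homeomorphism $\Phi$ of $\R^3$ carries a subarc $\sigma$ of $\gamma$ onto a segment. Complete the segment to a triangle, and let $K$ be the preimage of this triangle under $\Phi$. Then $\pi_1(\R^3\setminus K)\cong\Z$.

Let $z$ be a point of $\sigma$ other than its ends. It lies in $\D$, at a positive distance from both $K\setminus\sigma$ and $\gamma\setminus\sigma$. So $K$ and $\gamma$ coincide in a neighborhood of $z$. By Lemma~\ref{everywhere}, $\gamma$ ties a trefoil at a frame whose ball lies in this neighborhood, and hence so does $K$. Lemma~\ref{colors} now shows that $\pi_1(\R^3\setminus K)$ is not abelian, a contradiction.
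\end{proof}

\begin{discq*} ~
\begin{enumerate}
\item Does $\varepsilon^\beta\,b(\Gamma,\varepsilon)$ converge as $\varepsilon\to0$? A natural guess for the limit is a constant multiple of the duration $T$. The natural parametrization of $\gamma$ could then be read off from its knotting.
\item By the remark in Section~\ref{tubes}, the genus and the unknotting number of any knot within distance $\varepsilon$ of $\Gamma$ are at least $\varepsilon^{-\beta+o(1)}$. We have not proved matching upper bounds for these invariants, or for the crossing number.
\item Some wild arcs have simply connected complements, and others do not~\cite{FA}. Which is the case for $\gamma$? Are two independent samples of $\gamma$ related by a homeomorphism of $\R^3$?
\end{enumerate}
\end{discq*}

{\footnotesize
\begin{thebibliography}{MOSZ05}

\bibitem[BJ19]{BJ} M.~T. Barlow and A.~A. J\'arai. Geometry of uniform spanning forest components in high dimensions. \emph{Canad. J. Math.} 71, 2019.

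\bibitem[Del62]{Del} M.~Delbr\"uck. Knotting problems in biology. \emph{Proc. Sympos. Appl. Math.} 14, 1962.

\bibitem[DPS94]{DPS} Y.~Diao, N.~Pippenger and D.~W. Sumners. On random knots. \emph{J. Knot Theory Ramifications} 3, 1994.

\bibitem[FA48]{FA} R.~H. Fox and E.~Artin. Some wild cells and spheres in three-dimensional space. \emph{Ann. of Math.} 49, 1948.

\bibitem[FW61]{FW} H.~L. Frisch and E.~Wasserman. Chemical topology. \emph{J. Amer. Chem. Soc.} 83, 1961.

\bibitem[Jun94]{Jun} D.~Jungreis. Gaussian random polygons are globally knotted. \emph{J. Knot Theory Ramifications} 3, 1994.

\bibitem[Ken79]{Ken} W.~S. Kendall. The knotting of Brownian motion in 3-space. \emph{J. London Math. Soc.} 19, 1979.

\bibitem[Koz07]{Koz} G.~Kozma. The scaling limit of loop-erased random walk in three dimensions. \emph{Acta Math.} 199, 2007.

\bibitem[Law80]{Law80} G.~F. Lawler. A self-avoiding random walk. \emph{Duke Math. J.} 47, 1980.

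\bibitem[Law91]{Law91} G.~F. Lawler. \emph{Intersections of Random Walks}. Birkh\"auser, 1991.

\bibitem[Law99]{Law99} G.~F. Lawler. Loop-erased random walk. In \emph{Perplexing Problems in Probability}. Birkh\"auser, 1999.

\bibitem[Lic97]{Lic} W.~B.~R. Lickorish. \emph{An Introduction to Knot Theory}. Springer, 1997.

\bibitem[LL10]{LL} G.~F. Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem[LS18]{LS1} X.~Li and D.~Shiraishi. Convergence of three-dimensional loop-erased random walk in the natural parametrization. arXiv:1811.11685.

\bibitem[LS22]{LS2} X.~Li and D.~Shiraishi. The H\"older continuity of the scaling limit of three-dimensional loop-erased random walk. \emph{Electron. J. Probab.} 27, 2022.

\bibitem[Mas09]{Mas} R.~Masson. The growth exponent for planar loop-erased random walk. \emph{Electron. J. Probab.} 14, 2009.

\bibitem[MOSZ05]{MOSZ} B.~Marcone, E.~Orlandini, A.~L. Stella and F.~Zonta. What is the length of a knot in a polymer? \emph{J. Phys. A} 38, 2005.

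\bibitem[Pip89]{Pip} N.~Pippenger. Knots in random walks. \emph{Discrete Appl. Math.} 25, 1989.

\bibitem[Shi18]{Shi18} D.~Shiraishi. Growth exponent for loop-erased random walk in three dimensions. \emph{Ann. Probab.} 46, 2018.

\bibitem[Shi19]{Shi19} D.~Shiraishi. Hausdorff dimension of the scaling limit of loop-erased random walk in three dimensions. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55, 2019.

\bibitem[SS18]{SS} A.~Sapozhnikov and D.~Shiraishi. On Brownian motion, simple paths, and loops. \emph{Probab. Theory Related Fields} 172, 2018.

\bibitem[SW88]{SW} D.~W. Sumners and S.~G. Whittington. Knots in self-avoiding walks. \emph{J. Phys. A} 21, 1988.

\bibitem[Wil96]{Wil96} D.~B. Wilson. Generating random spanning trees more quickly than the cover time. \emph{Proc. 28th ACM Symposium on Theory of Computing}, 1996.

\bibitem[Wil10]{Wil10} D.~B. Wilson. Dimension of the loop-erased random walk in three dimensions. \emph{Phys. Rev. E} 82, 2010.

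\end{thebibliography}
}

\end{document}
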